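# Finite speed of propagation for the $\varphi^4_3$ quantum field at every coupling, mass and external field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the $\varphi^4_3$ quantum field in a domain of dependence is a function of the field near its base, for all parameters, including the critical point and the broken phases. The same argument gives Haag duality for all compact spatial regions and shows that the model has no non-trivial Doplicher–Haag–Roberts sectors.

## 1 Introduction

We study the causal structure of the $\varphi^4_3$ quantum field, the operator-valued solution of the formal equation
$$\partial_t^2\Phi-\Delta\Phi+(\sigma-\infty)\Phi+\lambda\Phi^3=h\quad\text{on }\mathbb R\times\mathbb R^2,\tag{1.1}$$
with $\lambda>0$ and $\sigma,h\in\mathbb R$. Definition 1 and Section 4 give it a precise meaning. For an open space-time region $\mathcal O$, let $\mathcal M(\mathcal O)$ be the von Neumann algebra generated by the $e^{i\Phi(f)}$ with real $f\in C_c^\infty(\mathcal O)$. For open $O\subset\mathbb R^2$, let $D(O)$ be the set of $(t,x)$ such that the closed disc of radius $|t|$ about $x$ lies in $O$. *Finite speed of propagation*, also called local primitive causality, means that
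$$\mathcal M(D(O))\subset\mathcal M(\mathcal N)\quad\text{for every open }\mathcal N\supset\{0\}\times O.\tag{1.2}$$
Haag and Schroer [HS] observed that this does not follow from the Wightman axioms. In two space-time dimensions it was proved by Segal [Se] and by Glimm and Jaffe [GJ1], who used it to remove the volume cutoff. Their argument applies the Trotter formula to the free Hamiltonian and the interaction on Fock space.

For $\varphi^4_3$ the Hamiltonian theory goes back to Glimm [Gl]. The Wightman axioms were verified in [FO, MS], see [SS] for strong coupling. Commuting local algebras and duality for wedges are provided by [DF, BW]. More recently, the Osterwalder–Schrader axioms were obtained by stochastic quantisation at weak coupling [DHYZ] and in the whole high temperature phase [PW]. Barashkov and Gunaratnam [BG] proved a Markov property on cylinders and constructed the Hamiltonian on the two-dimensional torus, leaving the Markov property on the full space open.

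We prove (1.2) for all $\lambda,\sigma,h$. When $h=0$ this covers both the plus and the minus state. We also prove Haag duality for every compact subset of $\mathbb R^2$, connected or not, and the split property. For the free field the last two properties go back to Araki [A2] and Buchholz [Bu]. Together they imply that every representation satisfying the criterion of [DHR] is a multiple of the vacuum representation. The precise statements are Theorems 2 and 3. We have not found them in the literature for any value of the parameters.

The main obstacle is that the model is not locally Fock. The law $\nu$ of the time-zero field is singular with respect to the free one, see [BG], so there is no free part to split off. We instead absorb the interaction into the ground state, as in [A1], so that the Hamiltonian acts as a diffusion generator on $L^2(\nu)$. Given the field in an annulus, the fields inside and outside turn out to have finite mutual information. A second change of reference vector then decouples them exactly. Our estimates are local in space and need no mass gap.

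We use the random walk representation [BFSp, BFS] and the inequality of Ding, Song and Sun [DSS]. The idea of combining these with stochastic localisation is due to Bauerschmidt and Dagallier [BD], see also [CE]. Our use of monotonicity at infinity follows Föllmer [Fö].

We write $z=(t,x)\in\mathbb R\times\mathbb R^2$ and identify $\mathbb R^2$ with the plane $\Pi=\{t=0\}$. The open cube of half-side $r$ about $z$ is $Q_r(z)$, with $Q_r=Q_r(0)$, and $K^\theta$ is the open $\theta$-neighbourhood of $K$. On a lattice of mesh $\varepsilon$, integrals are Riemann sums, $\delta_r(t)=\varepsilon^{-1}1_{t=r}$, and $\delta_P$ is the analogous function for a coordinate plane $P$. The $L^2$-gradient of a functional is denoted by $\partial$ in three dimensions and by $\nabla$ on $\Pi$. Constants, including those implicit in $\lesssim$, never depend on the mesh or the volume.

Section 2 defines the model and estimates the two-point function near a plane. Section 3 deduces bounds on conditional expectations and passes them to the continuum. Section 4 proves Euclidean invariance and identifies the Hamiltonian. The decoupling is carried out in Section 5, and Section 6 contains the main theorems. The correlation inequalities are listed in the appendix.

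## 2 The lattice measures and their two-point functions

### 2.1 The phases

Let $\Lambda=(\varepsilon\mathbb Z/L\mathbb Z)^3$, where $(\varepsilon,L)=(\varepsilon_n,L_n)\to(0,\infty)$ are powers of two and $n$ is large. Let $\Gamma=(1-\Delta)^{-1}$ and
$$\mu_n^{\sigma,h}(d\varphi)\propto\exp\Big(-\int_\Lambda\tfrac12\varphi(-\Delta+a)\varphi+\tfrac\lambda4\varphi^4-h\varphi\Big)d\varphi,\qquad a=\sigma-3\lambda\Gamma(0)+6\lambda^2\!\int\Gamma^3+o(1).$$
The term $o(1)$ does not depend on $\sigma$ and only serves to match the convention of [PW]. We take two facts from the literature.

**Proposition 1.**

(i) ([GH, Section 4]) *For all $\sigma,h$ there is a translation invariant coupling $\varphi=X+\zeta_1+\zeta_2$ in which $\varphi$ has law $\mu_n^{\sigma,h}$, the field $X$ is centred Gaussian with covariance $\Gamma$, the field $\zeta_1$ is uncorrelated with $X$, and*
$$\mathbb E\|\zeta_1\|_{H^{1/4}(\Lambda)}^2+\mathbb E\|\zeta_2\|_{H^{3/4}(\Lambda)}^2\lesssim L^3$$
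*locally uniformly in $\sigma,h$.*

(ii) ([BFS, BD] and [DHYZ, PW]) *If $\sigma_0$ is large, the two-point function $G^0$ of $\mu_n^{\sigma_0,0}$ satisfies $\int G^0\lesssim1$. The sequence $(\varepsilon_n,L_n)$ can be chosen so that these measures converge to a Euclidean invariant limit.*

In (i), $\zeta_1$ is the explicit term in the third Wiener chaos, and the weighted bounds of [GH] are averaged over translations. They are written there for $h=0$. The field $h$ adds a constant to the equation for the remainder $\phi$. This contributes one term $h\int\rho^4\phi$ to the energy estimate with weight $\rho$, and Young's inequality absorbs it into $\lambda\|\rho\phi\|_{L^4}^4$.

We fix $\sigma$, a large $\sigma_0>\sigma$, and a sequence as in (ii). Put $S(z)=\mathbb E\varphi(0)\varphi(z)$ and $m_n(h)=\mathbb E\varphi(0)$ under $\mu_n^{\sigma,h}$, and write $G$ for $S$ at $h=0$. By (i) and Cauchy–Schwarz,
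$$\int(1+|p|)^{1/8}\,|\hat S-\hat\Gamma|\,dp\lesssim1.\tag{2.1}$$
Since $m_n$ is concave on $[0,\infty)$ by the GHS inequality, we get
$$|G-\Gamma|\lesssim1,\qquad G(z)\lesssim1+(|z|+\varepsilon)^{-1},\qquad m_n(h)\lesssim1+h.\tag{2.2}$$

**Definition 1.** Let $h\ge0$. Pass to a subsequence along which $m_n$ converges on $(0,\infty)$ to a function $m$. If $h>0$, put $h_n=h$. If $h=0$, let $h_n\downarrow0$ so slowly that $m_n(h_n)\to m(0+)$. A *phase* is a limit point $\mu$ of $\mu_n:=\mu_n^{\sigma,h_n}$, or its image under $\varphi\mapsto-\varphi$.

For $h=0$ these are the plus and minus states. From now on we assume $\mu_n\to\mu$. By (2.1) the sharp-time fields $\varphi(t,g)$, $g\in C_c^\infty(\mathbb R^2)$, exist under $\mu$ and are limits in law of their lattice versions.

### 2.2 Decay near a plane

For $V:\Lambda\to[0,\infty]$, let $G_V$ be the two-point function at zero field with $a$ replaced by $a+V$. Let $G_{V,Q}$ be the same with $V=\infty$ outside $Q$. Put
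$$J_\eta u(z)=6\lambda^2\int_{Q_\eta}G(w)^3\,\big(u(z+w)-u(z)\big)\,dw.$$
We begin with a localised skeleton inequality and a form of the Simon–Lieb inequality.

**Lemma 1.** (i) *If $f\ge0$, $u=G_Vf$ and $\eta\le1$, then*
$$(-\Delta+V-J_\eta)u\le f+Wu,\qquad W(z)=C+3\lambda\big(\Gamma(0)-G_{V,Q_\eta(z)}(z,z)\big).$$
*For the mass $\sigma_0$ this also holds with the cubes replaced by $\Lambda$.*

(ii) *$G\le G_V+G_VVG$ as kernels.*

**Proof.** We use (A.1) and (A.2). Let $Q=Q_\eta(z)$. By the Griffiths and Lebowitz inequalities,
$$G_{V+2\lambda\ell}(z,z)\ge G_{V,Q}(z,z)-2\lambda\int_Q\ell(w)G(z-w)^2dw.$$
Insert this in (A.1) with $F=\varphi(z)^3$. In the term containing $\ell(w)$, split the walk at $w$ by (A.2) and bound the second piece by $G(z-w)$. This gives
$$\langle\varphi(z)^3\varphi(f)\rangle_V\ge3G_{V,Q}(z,z)u(z)-6\lambda\int_QG(z-w)^3u(w)\,dw.$$
Now (i) follows from the identity $(-\Delta+a+V)u+\lambda\langle\varphi^3\varphi(f)\rangle_V=f$ and from $\int_QG^3\le\int\Gamma^3+C$. For $\sigma_0$ the last bound also holds with $Q=\Lambda$, since $\int G^0\lesssim1$.

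For (ii), insert $1=e^{-\int V\ell_T}+\int_0^TV(\omega_r)e^{-\int V\ell_r}dr$ in the representation of $G$ and split the walk at time $r$. Then use $Z_0(\ell)e^{-\int V\ell}\le Z_V(\ell)$, which follows from the Griffiths inequality. ∎

Below, $\eta_0>0$ is a small constant, $z_0=(0,x_0)$, $s\ge1$, and
$$w_s(t)=\min\{(|t|+\varepsilon)^{-1},\,s(|t|+\varepsilon)^{-1/2}\}.$$
Note that $\int_{-1}^1w_s\lesssim\log2s$.

**Lemma 2.** *Let $\varepsilon\le\eta\le\eta_0$, let $0\le u\le A$ on $Q_{3\eta}(z_0)$, and put $\mathcal L=-\Delta+s\delta_0(t)-J_\eta$.*

(i) *Suppose $\mathcal Lu\le F(t)$ on $Q_\eta(z_0)$, with $F\ge0$ even, and that*
$$v_F(t)=\int_{|r|<\eta}\Big(\tfrac12\min(|t|,|r|)+\tfrac1s\Big)F(r)\,dr$$
*has $C^{1/2}$ seminorm $O(A)$. Then $u(t,x_0)\le v_F(t)+CA\eta^{-1}(|t|+1/s)$ for $|t|<\eta$.*

(ii) *Suppose $\mathcal Lu\le f_0(t)+C(\eta^{-1}+w_s)u$ on $Q_{2\eta}(z_0)$, where $f_0\ge0$ and $\int f_0\le A$. Then $u(t,x_0)\lesssim A\eta^{-2}(|t|+1/s)$ for $|t|<\eta$. If $\eta=\varepsilon$, the inequality for $\mathcal Lu$ is needed only at $z_0$.*

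**Proof.** (i) A direct computation gives $(-\Delta+s\delta_0)v_F=F$ for $|t|<\eta$. By (2.2), $|J_\eta v_F|\lesssim A$, $|J_\eta v_1|\lesssim\eta^2$ and $J_\eta|z-z_0|^2\lesssim\eta^2$. Hence, for $C'$ large,
$$v=v_F+A\eta^{-2}\big(C'v_1+|z-z_0|^2\big)$$
satisfies $\mathcal Lv\ge F$ on $Q_\eta(z_0)$ and $v\ge A$ outside this cube. The maximum principle gives $u\le v$. It remains to note that $v_1\lesssim\eta(|t|+1/s)$.

(ii) We may take $f_0$ even. Apply (i) at each point of $\Pi\cap Q_\eta(z_0)$, with $F=f_0+CA(\eta^{-1}+w_s)$. This gives $u\lesssim A\eta^{-1}(|t|+1/s)^{1/2}$ on $Q_\eta(z_0)$. Since $w_s\le s^{1/2}(|t|+\varepsilon)^{-3/4}$, it follows that
$$(\eta^{-1}+w_s)u\lesssim A\eta^{-1}(|t|+\varepsilon)^{-3/4}\quad\text{on }Q_\eta(z_0).$$
The right side is integrable in $t$. A second application of (i), with $A\eta^{-1}$ in place of $A$, proves the claim. ∎

To apply this we need a lower bound on the variance in a cube.

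**Lemma 3.** *For $\varepsilon\le\tau\le1$ we have $G_{0,Q_\tau(z)}(z,z)\ge\Gamma(0)-C/\tau$. Moreover $\int e^{c|z|}G^0(z)\,dz\lesssim1$ for some $c>0$.*

**Proof.** By the Griffiths inequality we may work with the mass $\sigma_0$ throughout. The function $\gamma(t)=\int G(t,x)dx$ is bounded, by the infrared bound and $\int G\lesssim1$. It decreases in $|t|$ by reflection positivity. So $\gamma$ and $\gamma*\gamma$ are $O((1+|t|)^{-1})$.

Let $V=s\delta_0$, $z=(t,x)$ with $0<t\le L/2$, and $\tau=\min(t,1)$. Condition on the field outside the half torus $t-\tau<t'<t-\tau+L/2$, which avoids $\Pi$. By [DSS] the conditional variance of $\varphi(z)$ is at most $G_V(z,z)$. By reflection, its mean is $G(0)-G(2\tau,0)$. The Lebowitz inequality also gives $G_V(z,z)\ge G(0)-s\int G(t,x)^2dx$. Hence $W\lesssim1+w_s$ in the version of Lemma 1(i) on $\Lambda$.

Apply that inequality to $u=G_V\delta_r\le\gamma(\cdot-r)$. The jumps longer than $\eta_0$ contribute $O(\gamma*\gamma(t-r))$. Lemma 2(ii) with $\eta=\eta_0$ and the symmetry of $G_V$ then yield
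$$s\int G_V\big((r,x),(0,y)\big)\,dy\lesssim(1+|r|)^{-1}.\tag{2.3}$$
This remains true if $V$ is increased.

Now use Lemma 1(ii) with $V=s\sum\delta_P$, summed over the six planes bounding $Q_\tau(z)$, and let $s\to\infty$. On these planes $G(\cdot-z)\lesssim1/\tau$, so (2.3) gives the first claim. With the two planes $t=\pm r$ we get instead $\gamma(t)\le Cr^{-1}\gamma(t-r)$ for $r<t\le L/2$. For large $r$ this gives exponential decay in each coordinate. ∎

**Definition 2.** A site $z$ has *depth $d$ at scale $\eta\le\eta_0$* for $V$ if there are a coordinate plane $P$ at distance $\tau<\eta$ from $z$ and $s\in[1,\infty]$ such that $d=\tau+1/s$ and $V\ge s\delta_P$ on the cube of half-side $3\eta$ about the projection of $z$ to $P$.

**Proposition 2.** *Let $z,z'$ have depths $d,d'$ at scales $\eta,\eta'$.*

(i) *Let $f=\delta_r\otimes g$, with $g\ge0$ bounded and compactly supported. If $P=\Pi$, or if $z$ is at distance at least $1$ from the support of $f$, then $G_Vf(z)\lesssim_g\eta^{-2}d$.*

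(ii) *If $|z-z'|\ge\delta\ge20\max(\eta,\eta',\varepsilon)$, then $G_V(z,z')\lesssim_\delta(\eta^{-2}d)(\eta'^{-2}d')$. Either factor may be replaced by $1$, and the assumption on that site is then not needed.*

(iii) *If $V=s\delta_0$ and $O\subset\Pi$ is bounded, then $\int_OG_V(x,y)\,dy\le s^{-1}+C_Os^{-9/8}$ for $x\in\Pi$.*

**Proof.** In (i) and (ii) we may lower $V$ so that it equals $s\delta_P$ on the cubes in question, and we may take $s<\infty$. Say $P=\Pi$. Lemma 3 with $\tau=\min(\eta,|t|)$ gives $W\lesssim\eta^{-1}+(|t|+\varepsilon)^{-1}$ on $Q_{2\eta}(z_0)$. Lemma 3 with $\tau=\eta$ and the Lebowitz inequality give $W\lesssim\eta^{-1}+s(|t|+\varepsilon)^{-1/2}$. So Lemma 2(ii) applies to every $G_Vf$. If $\eta<\varepsilon$ we apply it at scale $\varepsilon$, where only $V(z_0)$ matters.

Now (i) follows from $G_Vf\le Gf\lesssim1$. For (ii), apply the lemma near $z$ to $G_V(\cdot,w)$ for every $w$ in the cube at $z'$. Then apply it near $z'$ to $G_V(z,\cdot)$, with $A\lesssim\eta^{-2}d$.

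For (iii), let $u=G_V(\delta_0\otimes1_O)$. By (i), $u\lesssim|t|+1/s$. For $t\ne0$, apply Lemma 2(ii) to $G_V(\cdot,(t,x))$ at the points of $O$, at scale $\min(\eta_0,\max(\varepsilon,|t|/10))$. This gives $u\lesssim(1+|t|^{-4})/s$. Together the two bounds give $u\lesssim s^{-1/5}$. Finally apply Lemma 2(i) with $A\simeq s^{-1/5}$ and $F=\delta_0+CA(1+w_s)$. ∎

## 3 Conditional expectations on the lattice and in the limit

A *local observable* is a smooth real function $F$ of finitely many $\varphi(t_i,g_i)$, bounded together with its derivatives. It satisfies $|\partial F|\le f$, where $f$ is a finite sum of functions as in Proposition 2(i). We write $\mathbb E_n[F|K]$ for the conditional expectation given $\varphi|_K$.

Suppose that $\varphi|_K$ is known and that we observe $dY_s=1_{P(s)}(\varphi\,ds+dB_s)$. Here the sets $P(s)$ lie in a coordinate plane and $B$ is an independent cylindrical Brownian motion on that plane. By Bayes' formula, the conditional law $\mathbb E_s$ at time $s$ is a $\varphi^4$ measure with a random field and an additional mass $V_s$. This mass is infinite on $K$. Elsewhere it is the time for which a site has been observed, times the delta function of the plane. The filtering equation gives
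$$d\langle\mathbb E_sF\rangle=\int_{P(s)}\operatorname{Cov}_s(F,\varphi(w))^2\,dw\,ds,\tag{3.1}$$
and FKG and [DSS] give
$$|\operatorname{Cov}_s(F,\varphi(w))|\le\operatorname{Cov}_s(\varphi(f),\varphi(w))\le G_{V_s}f(w).\tag{3.2}$$

To *explore* a planar set with margin $\theta$ means to take for $P(s)$ its $\theta(1+s)^{-1/20}$-neighbourhood in its plane. At $s=\infty$ the field on the set is known. For $s\ge2$ every site of $P(s)$ has depth $2/s$ at scale $c\theta s^{-1/20}$. So the factor that it contributes in Proposition 2 is
$$\eta^{-2}d\lesssim_\theta(1+s)^{-9/10}.\tag{3.3}$$
For $s<2$ we simply use $G_V\le G$. The boundary of a finite union of cubes is explored by exploring all its faces with independent noises.

### 3.1 Uniform estimates

**Lemma 4.** *For every local observable $F$,*
$$\lim_{R\to\infty}\limsup_n\,\sup_{K\subset\Lambda}\big\|\mathbb E_n[F|K\cup Q_R^c]-\mathbb E_n[F|K]\big\|_{L^2}=0.$$

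**Proof.** First replace $h_n$ by a fixed $h'>h$, and allow any $F$ with $|\partial F|\lesssim f$. By GHS, $\int\operatorname{Cov}(\varphi(0),\varphi(z))dz=m_n'(h')\le m_n(h')/h'$. So for some $R'\in[R/2,R]$, the integral of $\operatorname{Cov}(\varphi(f),\varphi(\cdot))$ over the six planes bounding $Q_{R'}$ is $O(1/R)$.

Explore $\partial Q_{R'}$, given $\varphi|_K$. The quantities $\mathbb E_s\varphi(f)$ and $\mathbb E_s\varphi(w)$ increase with $\varphi$ and with the noise. By FKG, the mean of $\operatorname{Cov}_s(\varphi(f),\varphi(w))$ is therefore at most $\operatorname{Cov}(\varphi(f),\varphi(w))$. By the lattice Markov property and (3.1)–(3.3), the square of the norm in the statement is
$$\lesssim\int_0^\infty(1+s)^{-9/10}\min\{R^{-1},R^2(1+s)^{-9/10}\}\,ds\lesssim R^{-2/5}.$$

Now let $F$ be increasing, and couple $\mu_n$ below $\mu_n^{\sigma,h'}$. For any conditioning set, the two conditional expectations of $F$ are ordered. Their $L^1$ distance is thus the difference of their means, which is $O(m_n(h')-m_n(h_n))$. By Definition 1 this vanishes as $n\to\infty$ and then $h'\downarrow h$. So the lemma holds in $L^1$ for $F+\varphi(f)$ and for $\varphi(f)$, hence for $F$. Since $F$ is bounded, it holds in $L^2$. ∎

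**Lemma 5.** *Let $O\subset\Pi$ be bounded. Conditionally on $\varphi|_{\Pi\setminus O}$, every $\psi\in C_b^1(\mathbb R^O)$ satisfies $\operatorname{Var}\psi\lesssim_O\mathbb E\int_O|\nabla\psi|^2$.*

**Proof.** Take $P(s)=O$ and $u_s=\operatorname{Cov}_s(\psi,\varphi(\cdot))\in L^2(O)$. The drift of $u_s$ is $-C_su_s$, where $C_s$ is the conditional covariance operator on $L^2(O)$. By (3.2) and Proposition 2(iii), $\|C_s\|$ is bounded, and it is at most $s^{-1}+Cs^{-9/8}$ for $s\ge1$. Gronwall's lemma gives
$$\mathbb E\|u_s\|^2\lesssim(1+s)^{-2}\,\mathbb E\|ru_r\|^2\qquad(r>s+1).$$
If $p$ is the conditional density of $\varphi|_O$, integration by parts gives $ru_r=\mathbb E_r\nabla\psi+\operatorname{Cov}_r(\psi,\nabla\log p)$. For fixed $n$ this tends to $\nabla\psi$ in $L^2$ as $r\to\infty$. Now integrate (3.1). ∎

**Lemma 6.** *Let $O,K,K'\subset\Pi$, with $O$ bounded and $\operatorname{dist}(O,K')\ge\delta$. The following hold with constants depending only on $O$ and $\delta$.*

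(i) *The mutual information of $\varphi|_O$ and $\varphi|_{K'}$, given $\varphi|_K$, is bounded.*

(ii) *If $K\supset O^\delta$, then for all small lattice times $t>0$ the random function*
$$Z_t=t^{-1}\big(\mathbb E_n[\varphi(t,\cdot)|K\cup K']-\mathbb E_n[\varphi(t,\cdot)|K]\big)$$
*satisfies $\mathbb E\exp(c\|Z_t\|^2_{L^2(O)})\le2$.*

**Proof.** Choose two nested boundaries of finite unions of cubes which separate $O$ from $K'$ in $\mathbb R^3$. We take them at distance of order $\delta$ from $O$, from the complement of its $\delta$-neighbourhood, and from each other. Given $\varphi|_K$, explore them with a small margin, obtaining observations $Y$ and $Y'$.

By the Markov property, the information in (i) is at most that between $Y$ and $Y'$. By Girsanov's theorem the latter equals
$$\frac12\int_0^\infty\mathbb E\int_{P(s)}\big(\mathbb E[\varphi(w)|K,Y_{\le s},Y']-\mathbb E[\varphi(w)|K,Y_{\le s}]\big)^2dw\,ds.$$
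Apply (3.1) to $Y'$, and then (3.2), (3.3) and Proposition 2(ii). The result is $\lesssim\iint(1+s)^{-9/5}(1+s')^{-9/5}ds\,ds'$.

For (ii), consider the $L^2(O)$-valued continuous martingale $N_s=t^{-1}\mathbb E[\varphi(t,\cdot)|K,Y_{\le s}]$. The sites of $\{t\}\times O$ have depth $t$ at a scale of order $\delta$. By Proposition 2(ii), the total quadratic variation of $N$ is bounded by a constant. So $\|N_\infty-N_0\|$ has Gaussian tails. By the Markov property $Z_t=\mathbb E[N_\infty-N_0|K\cup K']$, and Jensen's inequality applies. ∎

### 3.2 The continuum limit

Let $\nu$ be the law of $\varphi(0,\cdot)$ under $\mu$. For open $K\subset\mathbb R^2$, let $\mathcal C(K)$ be the algebra of smooth functions, bounded with their derivatives, of finitely many $\varphi(g):=\varphi(0,g)$ with $g\in C_c^\infty(K)$. Let $\mathcal F_K$ be the $\sigma$-algebra that it generates, modulo null sets. Write $\mathcal C=\mathcal C(\mathbb R^2)$.

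Lattice random variables $\Psi_n$ *converge strongly* to $\Psi\in L^2(\nu)$ if there are $\psi_j\in\mathcal C$ with $\psi_j\to\Psi$ and $\lim_j\limsup_n\|\Psi_n-\psi_j\|_{L^2(\mu_n)}=0$. Finite families that converge strongly also converge in law. The next lemma shows that Lipschitz functions cannot depend on modes which disappear in the limit.

**Lemma 7.** *Let $\Psi_n$ be uniformly bounded functions of the field on a bounded set $P\subset\Pi$, with $|\nabla\Psi_n(x)|\le k(x)$ for a bounded function $k$. Given $\theta,\kappa>0$, there is $\psi\in\mathcal C(P^\theta)$ such that $|\nabla\psi(x)|\le\sup_{|y-x|<\theta}k(y)$ and $\|\Psi_n-\psi\|_{L^2(\mu_n)}\le\kappa$ along a subsequence.*

**Proof.** By Proposition 1(i), on $\Pi$ we have $\varphi=X+\zeta$ with $\mathbb E\zeta(x)^2\lesssim1$ and $\mathbb E|\zeta(x)-\zeta(y)|^2\lesssim|x-y|^{1/2}$. So $\zeta$ is tight in $L^1_{\rm loc}$. The covariance of $X$ on $\Pi$ has symbol $c(p)\lesssim(1+|p|)^{-1}$.

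Let $\varrho_j\ge0$ be a compactly supported mollifier at scale $1/j$ with $\hat\varrho_j\ge0$. Put $\Psi_{n,j}(\varphi)=\mathbb E\Psi_n(\varrho_j*\varphi+X')$, where $X'$ is Gaussian with covariance $c(1-\hat\varrho_j^2)$. On each Wiener chaos of $X$, this operation multiplies the kernel by $\prod_i\hat\varrho_j(p_i)$. Since $(1-\prod a_i)^2\le\sum(1-a_i)$ for $a_i\in[0,1]$,
$$\mathbb E|\Psi_n(X)-\Psi_{n,j}(X)|^2\le\mathbb E\langle\nabla\Psi_n,c(1-\hat\varrho_j)\nabla\Psi_n\rangle\lesssim1/j.$$
Applying this to $\Psi_n(\cdot+y)$ shows that $(\Psi_n-\Psi_{n,j})(X+y)\to0$ as $j\to\infty$, uniformly in large $n$, for each fixed smooth $y$. Both functions are uniformly Lipschitz on $L^1(P^1)$. With high probability, $\zeta$ is close to one of finitely many such $y$. Hence $\lim_j\limsup_n\|\Psi_n-\Psi_{n,j}\|_{L^2(\mu_n)}=0$.

For fixed $j$, replacing $\varrho_j*\varphi$ by its averages over small squares causes a small error. We obtain equi-Lipschitz functions of finitely many $\varphi(g_i)$. Apply the Arzelà–Ascoli theorem and mollify the limit. Each step only averages the gradient bound over short distances. ∎

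Call an open set $K$ *regular* if $\bigcap_{\theta>0}\mathcal F_{K^\theta}=\mathcal F_K$. For a local observable $F$, put $e_n(K)=\|F-\mathbb E_n[F|K]\|_{L^2}$ and $e(K)=\|F-\mathbb E[F|\mathcal F_K]\|_{L^2}$.

**Proposition 3.** *For every open $K$ and $\theta>0$,*
$$e(K^\theta)\le\liminf e_n(K)\le\limsup e_n(K)\le e(K).\tag{3.4}$$
*If $K$ is regular, the following hold.*

(i) *$\mathbb E_n[F|K]\to\mathbb E[F|\mathcal F_K]$ strongly.*

(ii) *If $O$ is bounded and at positive distance from $K^c$, then $\mathbb E[F|\mathcal F_K]$ is an $L^2$ limit of elements of $\mathcal C(K)$ whose gradients are uniformly bounded on $O$.*

(iii) *$\bigcap_R\mathcal F_{K\cup\{|x|>R\}}=\mathcal F_K$.*

**Proof.** The last inequality in (3.4) follows by testing with $\mathcal C(K)$.

Let $P\subset\Pi$ be bounded, and observe the field on $P^\theta$ up to time $s$. If we continued by exploring $P$, we would learn $\varphi|_P$. So (3.1)–(3.3) give
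$$\|F-\mathbb E_sF\|_{L^2}^2\le e_n(P)^2+C_{P,\theta}\,s^{-4/5}.$$
Let $\Psi_n$ be the average of $\mathbb E_sF$ over the noise. By Jensen's inequality it satisfies the same bound. It is a function of $\varphi|_{P^\theta}$, and its gradient is the noise average of $s\operatorname{Cov}_s(F,\varphi(x))$. This is $O(s)$ everywhere. By Proposition 2(i) it is $O(\eta^{-2})$, uniformly in $s$, at distance $5\eta$ from the complement of $P^\theta$. Lemma 7 now gives, for every $\kappa>0$, a function $\psi\in\mathcal C(P^{2\theta})$ with such an interior gradient bound and
$$\|F-\psi\|_{L^2(\mu)}\le\liminf e_n(P)+\kappa.$$

Taking $P=K\cap Q_R$ and using Lemma 4 proves (3.4). Letting $P$ increase to $K$ through relatively compact open subsets proves (ii).

For regular $K$ we get $e_n(K)\to e(K)$. Then (i) follows from $\|\mathbb E_n[F|K]-\psi\|^2=\|F-\psi\|^2-e_n(K)^2$ for $\psi\in\mathcal C(K)$. Finally, (3.4) and Lemma 4 give $e(K\cup\{|x|>R\})\ge e(K)-o(1)$ for every $F$, which is (iii). ∎

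## 4 Euclidean invariance and the Hamiltonian

We shall twice use the following fact. If a random vector $\xi$ satisfies $\mathbb Ee^{\langle y,\xi\rangle}\le e^{\langle y,Ay\rangle/2}$ for all $y$, then
$$\mathbb E\big||\xi|^2-\mathbb E|\xi|^2\big|\lesssim\|A\|_{\rm HS}+\operatorname{Tr}A-\mathbb E|\xi|^2.\tag{4.1}$$
Indeed, integrating over Gaussian $y$ gives $\mathbb Ee^{\kappa|\xi|^2}\le\det(1-2\kappa A)^{-1/2}$. The choice $\kappa=1/(4\|A\|_{\rm HS})$ then gives $\mathbb E(|\xi|^2-\operatorname{Tr}A)_+\lesssim\|A\|_{\rm HS}$.

**Proposition 4.** *The measure $\mu$ is Euclidean invariant, reflection positive and clustering, and*
$$|\mathbb Ee^{\varphi(f)}|\le\exp C(\|f\|_{L^1}+\|f\|_{L^2}^2).$$

**Proof.** Moments are positive, so we may take $f\ge0$ in the bound. By GHS, the magnetisation in the field $h_n+f$ is at most $m_n(h_n+1)+C_1f$. Here $C_1$ is the covariance in the field $h_n+1$, whose norm is at most $m_n(h_n+1)$. This gives the bound. Reflection positivity and invariance under translations and coordinate reflections pass to the limit. Clustering is Lemma 4 with $K=\emptyset$.

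It remains to treat rotations. By the monotone coupling in Lemma 4 we may assume $h>0$. We compare $\mu$ with the weak coupling boundary conditions of Glimm and Jaffe. Let $M=\sigma_0-\sigma$, let $B$ be a ball about the origin, and let $\mu_n^B$ have parameters $(\sigma,h)$ in $B$ and $(\sigma_0,0)$ outside.

*Step 1: $\mu_n^B$ has a rotation invariant limit.* Its density with respect to $\mu_n^{\sigma_0,0}$ is proportional to $\exp(\frac M2(q-\mathbb Eq)+h\varphi(1_B))$, where $q=\int_B\varphi^2$. By the Lebowitz and Griffiths inequalities and (2.2), the second derivative of $\theta\mapsto\log\mathbb Ee^{\theta q}$ is locally bounded. So these densities are uniformly integrable.

For a radial mollifier $\varrho_j$ on $\mathbb R^3$, put
$$q_j=\int_B\varphi\,(\varrho_j*\varphi),\qquad q_j'=\tfrac12\int_B\!\int\varrho_j(z-w)(\varphi(z)-\varphi(w))^2dw\,dz.$$
Then $q-q_j-q_j'=\frac12\int(1_B-\varrho_j*1_B)\varphi^2$, whose variance tends to zero as $j\to\infty$ by the Lebowitz inequality. By Gaussian domination, (4.1) applies to $q_j'$. Writing $\hat p^2$ for the symbol of $-\Delta$, we have
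$$\|A\|_{\rm HS}^2\le|B|\int(1-\hat\varrho_j)^2\hat p^{-4}dp,\qquad\operatorname{Tr}A-\mathbb Eq_j'=|B|\int(1-\hat\varrho_j)(\hat p^{-2}-\hat G^0)\,dp.$$
Both tend to zero uniformly in $n$, the second by (2.1). Thus $q-\mathbb Eq$ converges in law, jointly with $\varphi$, to the rotation invariant functional $\lim_j(q_j-\mathbb Eq_j)$. Proposition 1(ii) completes this step.

*Step 2: comparison with $\mu_n$.* Let $f\ge0$ and $0\le U\le M$. In a bounded nonnegative field, lowering the mass by $U$ (to a value at least $\sigma$) raises $\mathbb E\varphi(f)$ by no more than adding a field $CU$ does.

To see this, lower the mass by $\theta U$ and add the field $k(\theta)U$. By GHS, the derivative of $\mathbb E\varphi(f)$ in $\theta$ is at most
$$\int U(z)\,\big(\mathbb E\varphi(z)+k'\big)\operatorname{Cov}(\varphi(f),\varphi(z))\,dz.$$
By (2.2), $\mathbb E\varphi(z)\le C(1+k)$. It is enough to solve $k'=-C(1+k)$ with $k(1)=0$.

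Use this with $U=M1_{B^c}$ in the additional fields $\theta f$, $0\le\theta\le1$. By GHS, covariances decrease as the field increases, so
$$0\le\log\mathbb E_ne^{\varphi(f)}-\log\mathbb E_n^Be^{\varphi(f)}\lesssim\int_{B^c}\operatorname{Cov}^B(\varphi(f),\varphi(z))\,dz.\tag{4.2}$$
Use it again with $U=M1_B$, together with GHS, to get
$$h\operatorname{Cov}^B(\varphi(1_B),\varphi(z))\le\mathbb E_n^B\varphi(z)\lesssim(G^0*1_B)(z).$$
By Lemma 3, the integral of the right side over $B^c$ is $o(|B|)$. So the average of (4.2) over the translates of $f$ supported in $B$ tends to zero as $B\uparrow\mathbb R^3$. By Step 1, $\mathbb Ee^{\varphi(f)}$ is therefore unchanged when $f\ge0$ is rotated. These quantities determine $\mu$. ∎

Proposition 4 verifies the axioms of [GJ2, Section 6.1]. The reconstruction theorem [GJ2, Chapter 19], see also [DF], yields a Poincaré covariant Wightman field $\Phi$ with Hamiltonian $H\ge0$ and a unique vacuum $\Omega$. It also gives the following facts.

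- The time-zero field $\varphi(g)$ is form bounded by $H+1$.
- The operator $\Phi(f)=\int e^{itH}\varphi(f(t,\cdot))e^{-itH}dt$ is essentially self-adjoint on $\mathcal D(H)$.
- The algebras $\mathcal M(\mathcal O)$ of spacelike separated regions commute.

By the Trotter formula, the algebra of a union of open sets is generated by their algebras. By the Reeh–Schlieder theorem, $\Omega$ is cyclic for $\mathcal M(\mathcal O)$ whenever $\mathcal O\neq\emptyset$.

Write $\nabla_g\psi=\langle g,\nabla\psi\rangle$, and let $\nabla_O\psi\in L^2(\nu;L^2(O))$ be the restriction of the gradient to $O$.

**Proposition 5.** *The Hilbert space is $L^2(\nu)$, with $\Omega=1$ and $e^{-tH}\psi=\mathbb E[\psi(\varphi(t,\cdot))|\mathcal F_{\mathbb R^2}]$. Each $\varphi(g)$ lies in $\mathcal D(H)$. With $b(g)=H\varphi(g)$, every $\psi=\psi(\varphi(g_1),\dots,\varphi(g_k))\in\mathcal C$ satisfies*
$$H\psi=\sum_i b(g_i)\partial_i\psi-\tfrac12\sum_{i,j}\langle g_i,g_j\rangle\partial_i\partial_j\psi,\qquad\mathbb E\nabla_g\psi=2\,\mathbb E[b(g)\psi].\tag{4.3}$$
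*For bounded open $O$, the operator $\nabla_O$ is closable on $\mathcal C$, and the domain $\mathcal D_O$ of its closure contains $\mathcal D(H^{1/2})$.*

**Proof.** Let $F$ be a local observable at positive times and $\Theta F$ its reflection. On the lattice they are independent given the field on $\Pi\cup Q_R^c$, and they have the same conditional expectation given $\Pi$. Lemma 4 and Proposition 3(i) give $\mathbb E[F\,\Theta F]=\|\mathbb E[F|\mathcal F_{\mathbb R^2}]\|^2$. This identifies the Hilbert space and the semigroup.

Let $\|g\|_{L^2}=1$ and $\xi_t=\varphi(t,g)-\varphi(0,g)$. In the limit, $\hat S-\hat\Gamma$ is a finite rotation invariant measure, by (2.1) and Proposition 4. The spherical averages of $p_0^2|\hat g(p_1,p_2)|^2$ are bounded. Hence $\mathbb E\xi_t^2=t+O(t^2)$, as for the free field. By the spectral theorem $\varphi(g)\in\mathcal D(H)$.

By Gaussian domination, the vector of $\lfloor T/t\rfloor$ consecutive increments of length $t$ satisfies the hypothesis of (4.1) with $A=t\,\mathrm{Id}$. So $\xi_t=O(\sqrt t)$ in every $L^p$, and the sum of the squared increments tends to $T$ in $L^1$ as $t\to0$. For $\chi\in\mathcal C$, stationarity now gives $t^{-1}\mathbb E[\chi\xi_t^2]=\mathbb E\chi+O(\sqrt T)+o(1)$. Thus $t^{-1}\mathbb E[\xi_t^2|\mathcal F_{\mathbb R^2}]\to1$ weakly in $L^2$. Polarisation and Taylor's formula give (4.3), and closability follows.

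Finally let $\psi\in\mathcal D_O\cap\mathcal D(H^{1/2})$ and $\chi_i\in\mathcal C$ be real. Let $g_i\in C_c^\infty(O)$ be orthonormal, with increments $\xi_t^i$, and write $\psi_t=\psi(\varphi(t,\cdot))$. By time reversal,
$$t^{-1}\mathbb E[(\psi_t-\psi_0)\chi_{i,0}\,\xi_t^i]=-t^{-1}\mathbb E[\psi_0(\chi_{i,t}+\chi_{i,0})\xi^i_t]\to\mathbb E[\psi(2b(g_i)-\nabla_{g_i})\chi_i]=\mathbb E[\chi_i\nabla_{g_i}\psi].$$
Summing over $i$ and using Cauchy–Schwarz gives $\|\nabla_O\psi\|^2\le2\|H^{1/2}\psi\|^2$. The spaces $e^{-tH}\mathcal C$ span a core for $H^{1/2}$, and they lie in $\mathcal D_O$ by Proposition 3(ii). ∎

## 5 Decoupling across an annulus

We first describe the argument for a smooth positive density $p(u,m,v)$ in finitely many variables, which stand for the field inside, on and outside an annulus. Put
$$\rho=\frac{p(u,v|m)}{p(u|m)\,p(v|m)}.$$
The vectors $\psi(u,m)\rho^{-1/2}\in L^2(p)$ form the kernel of $\partial_v+\frac12\partial_v\log\rho$. This operator differs from the generator of translations in $v$ by a function of $(m,v)$. So an operator commuting with the observables on and outside the annulus preserves this kernel, and acts on $u$ alone. The same holds with $u$ and $v$ exchanged, and two such operators commute.

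Fix a nonempty compact $B\subset\mathbb R^2$ and let $d_B$ be the distance to $B$. For $0<r_1<r_2$ put
$$K_1=\{d_B<r_2\},\qquad K_2=\{d_B>r_1\},\qquad K_0=K_1\cap K_2,\qquad\mathcal F_i=\mathcal F_{K_i}.$$
Call $(r_1,r_2)$ *admissible* if each $\mathcal F_i$ is the intersection over $\theta>0$ of its analogues for $(r_1-\theta,r_2+\theta)$. The $K_i$ are then regular. A monotone family of projections on a separable Hilbert space has only countably many jumps, so admissible pairs are dense. We fix one.

In the next two lemmas, $O$ ranges over the sets $\{d_B>r_2,\ |x|<R\}$. The lemmas also hold, with the same proofs, when $\mathcal F_1$ and $\mathcal F_2$ are exchanged and $O=\{d_B<r_1\}$. All these sets have boundaries of measure zero.

**Lemma 8.** (i) *$\bigcap_O\ker\nabla_O=L^2(\mathcal F_1)$.*

(ii) *There is an $L^2(O)$-valued random variable $\beta$ such that $\mathbb Ee^{c\|\beta\|^2}<\infty$ and*
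$$\langle\beta,g\rangle=b(g)-\mathbb E[b(g)|\mathcal F_2],\qquad g\in C_c^\infty(O).$$

(iii) *If $\psi\in\mathcal D_O$ is bounded, then $\mathbb E[\psi|\mathcal F_2]\in\mathcal D_O$, with gradient $\mathbb E[\nabla_O\psi-2\beta\psi|\mathcal F_2]$.*

**Proof.** (i) The kernel contains $\mathcal C(K_1)$ and is closed. Conversely, let $K=\{d_B<r\}\cup\{|x|>R-1\}$ with $r>r_2$. Lemma 5 and (3.4) give $\|\psi-\mathbb E[\psi|\mathcal F_K]\|\lesssim\|\nabla_O\psi\|$ on $\mathcal C$, hence on $\mathcal D_O$. For $r$ outside a countable set, Proposition 3(iii) allows us to let $R\to\infty$. Then let $r\downarrow r_2$.

(ii) Since $\varphi(g)$ is $\mathcal F_2$-measurable, $b(g)-\mathbb E[b(g)|\mathcal F_2]$ is the $L^2$ limit as $t\downarrow0$ of
$$-t^{-1}\big(\mathbb E[\varphi(t,g)|\mathcal F_{\mathbb R^2}]-\mathbb E[\varphi(t,g)|\mathcal F_2]\big).$$
By Proposition 3(i) and truncation, this is the strong limit of $-\langle Z_t,g\rangle$ from Lemma 6(ii), with $K=K_2$ and $K'=K_2^c$. Apply Fatou's lemma to finite orthonormal families of functions $g$.

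(iii) Let $\psi\in\mathcal C$ and $\psi_2=\mathbb E[\psi|\mathcal F_2]$. By Proposition 3(ii), $\psi_2\in\mathcal D_O$ and its gradient is $\mathcal F_2$-measurable. For $\chi\in\mathcal C(K_2)$, two uses of (4.3) give
$$\mathbb E[\chi\nabla_g\psi_2]=\mathbb E\big[\psi\,(2\mathbb E[b(g)|\mathcal F_2]\chi-\nabla_g\chi)\big]=\mathbb E\big[\chi\,(\nabla_g\psi-2\langle\beta,g\rangle\psi)\big].$$
The general case follows by bounded approximation. ∎

Let $\mathcal K_1$ be the closed space of those $\psi\in L^2(\nu)$ which, for each $O$, are limits of $\psi_j\in\mathcal C$ with $(\nabla_O-\beta)\psi_j\to0$. By truncation and bounded approximation, we may equally allow $\psi_j\in\mathcal D_O$ with $\beta\psi_j\in L^2$. The space $\mathcal K_1$ is invariant under $\mathcal C(K_1)$, hence under $L^\infty(\mathcal F_1)$. Define $\mathcal K_2$ symmetrically.

**Lemma 9.** *There is an almost surely positive $\widetilde\Omega\in L^2(\nu)$ such that $\mathcal K_i=\overline{L^\infty(\mathcal F_i)\widetilde\Omega}$ for $i=1,2$.*

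**Proof.** *Step 1: the density.* On $\mathcal F_1\otimes\mathcal F_2$, compare the law of $(\varphi,\varphi)$ with the measure
$$\tilde\nu(A\times A')=\mathbb E\big[\nu(A|\mathcal F_0)\,\nu(A'|\mathcal F_0)\big].$$
Let $\mathcal P_k$ be increasing finite partitions which generate $\mathcal F_1$ and consist of cylinder sets with null boundary. On $\sigma(\mathcal P_k)\otimes\mathcal F_2$ the density is
$$\rho_k=\sum_{A\in\mathcal P_k}1_A\,\frac{\nu(A|\mathcal F_2)}{\nu(A|\mathcal F_0)}.$$
By Proposition 3(i), the relative entropy $\mathbb E\log\rho_k$ is the limit of its lattice analogue. Lemma 6(i) bounds this uniformly in $k$. So $\rho_k$ is a uniformly integrable $\tilde\nu$-martingale, and its limit $\rho$ is the density on $\mathcal F_1\otimes\mathcal F_2$. In particular $\rho$ is unchanged when the indices are exchanged. Evaluating at $(\varphi,\varphi)$, we have $\rho_k\to\rho\in(0,\infty)$ $\nu$-almost surely and $\mathbb E\rho^{-1}\le1$. Put $\widetilde\Omega=\rho^{-1/2}$.

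*Step 2: $\widetilde\Omega\in\mathcal K_1$.* The functions $1_A$ and $\nu(A|\mathcal F_0)$ lie in $\ker\nabla_O$. For $f\in C_c^1(0,\infty)$, Lemma 8(iii) and the chain rule give
$$\nabla_Of(\rho_k)=-2\rho_kf'(\rho_k)\,\mathbb E[\beta|\mathcal P_k\vee\mathcal F_2].$$
Here one first restricts to $\{\nu(A|\mathcal F_0)>\theta\}$ and then lets $\theta\to0$. By martingale convergence, $f(\rho)\in\mathcal D_O$ and $\nabla_Of(\rho)=-2\rho f'(\rho)\beta$.

Let $\psi_j=\rho^{-1/2}\vartheta(j^{-1}\log\rho)$, where $\vartheta\in C_c^\infty(-1,1)$ and $\vartheta(0)=1$. Then $\psi_j\to\widetilde\Omega$ and
$$\|(\nabla_O-\beta)\psi_j\|^2\lesssim j^{-2}\,\mathbb E\big[1_{\rho\ge e^{-j}}\,\rho^{-1}\|\beta\|^2\big]\le j^{-2}\Big(Cj+e^j\,\mathbb E\big[\|\beta\|^21_{\|\beta\|^2>Cj}\big]\Big).$$
For $C$ large this tends to zero, by Lemma 8(ii).

*Step 3: there are no other vectors.* For $\psi\in\mathcal C$, put $N(\psi)=(1+\mathbb E[|\psi|^2|\mathcal F_2])^{1/2}$. By Lemma 8(iii),
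$$N(\psi)\,\nabla_ON(\psi)=\operatorname{Re}\,\mathbb E[\bar\psi\,(\nabla_O-\beta)\psi|\mathcal F_2].$$
So $\|\nabla_ON(\psi)\|\le\|(\nabla_O-\beta)\psi\|$. The map $N$ is continuous on $L^2(\nu)$, so Lemma 8(i) shows that $N(\psi)$ is $\mathcal F_1$-measurable for $\psi\in\mathcal K_1$. By polarisation, $\mathbb E[\bar\chi\psi|\mathcal F_2]$ is $\mathcal F_1\cap\mathcal F_2$-measurable for all $\chi,\psi\in\mathcal K_1$.

Suppose $\psi\in\mathcal K_1$ is orthogonal to $L^\infty(\mathcal F_1)\widetilde\Omega$, and let $\alpha\in L^\infty(\mathcal F_1)$. Testing against $L^\infty(\mathcal F_1\cap\mathcal F_2)$ gives $\mathbb E[\alpha\widetilde\Omega\psi|\mathcal F_2]=0$. Since $\mathcal F_1\vee\mathcal F_2=\mathcal F_{\mathbb R^2}$ and $\widetilde\Omega>0$, it follows that $\psi=0$. ∎

For $\tau>0$ define
$$\mathcal T_1=\mathcal M\big((-\tau,\tau)\times K_2\big)',\qquad\mathcal T_2=\mathcal M\big((-\tau,\tau)\times K_1\big)'.$$

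**Theorem 1.** *The algebra $\mathcal T_1$ commutes with $L^\infty(\mathcal F_2)$, the algebra $\mathcal T_2$ commutes with $L^\infty(\mathcal F_1)$, and $\mathcal T_1$ commutes with $\mathcal T_2$. In particular,*
$$\mathcal M\big((-\tau,\tau)\times\{d_B>r_1\}\big)'\subset\mathcal M\big((-\tau,\tau)\times\{d_B<r_2\}\big).\tag{5.1}$$
*Moreover, $\mathcal A_i=\mathcal T_i\vee L^\infty(\mathcal F_i)$ is of type I, and its centre lies in $L^\infty(\mathcal F_i)$.*

**Proof.** We first show that $T\in\mathcal T_1$ commutes with $L^\infty(\mathcal F_2)$ and preserves $\mathcal K_1$. Both properties survive strong limits. So we may replace $T$ by a smooth average of $e^{itH}Te^{-itH}$ over $|t|<\tau/2$. Then $T$ and $T^*$ preserve $\mathcal D(H)$. The commutator $[H,T]$ is bounded and is another such average.

Both $T$ and $[H,T]$ commute with $\Phi(f)$ for $f$ supported in $(-\tau/2,\tau/2)\times K_2$. Take matrix elements between vectors of $\mathcal C$, and let $f\to\delta_0\otimes g$ using the form bound. Since $\mathcal C$ is a core for multiplication by $\varphi(g)$, both operators commute with $L^\infty(\mathcal F_2)$.

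Let $g\in C_c^\infty(O)$ and $F=\theta^{-1}\sin(\theta\varphi(g))$. By the Jacobi identity, $T$ commutes with $[H,F]$ as a form on $\mathcal C$. By (4.3), $[H,F]\to b(g)-\nabla_g$ on $\mathcal C$ as $\theta\to0$. Now $T\mathcal C\subset\mathcal D(H)\subset\mathcal D_O$, and $T$ commutes with multiplication by $\mathbb E[b(g)|\mathcal F_2]$. Integrating by parts and summing over an orthonormal basis, we obtain
$$(\nabla_O-\beta)T\psi=T(\nabla_O-\beta)\psi,\qquad\psi\in\mathcal C.$$
In particular $\beta T\psi\in L^2$. Hence $T\mathcal K_1\subset\mathcal K_1$. The same argument applies to $\mathcal T_2$.

Let $T_i\in\mathcal T_i$ and $\alpha_i\in L^\infty(\mathcal F_i)$. By Lemma 9, $T_i\alpha_i\widetilde\Omega=F_i\widetilde\Omega$ with $F_i$ measurable for $\mathcal F_i$. Since $T_2$ commutes with multiplication by $\alpha_1$ and $F_1$, and $T_1$ with multiplication by $\alpha_2$ and $F_2$,
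$$T_2T_1\,\alpha_1\alpha_2\widetilde\Omega=F_1F_2\widetilde\Omega=T_1T_2\,\alpha_1\alpha_2\widetilde\Omega.$$
The vectors $\alpha_1\alpha_2\widetilde\Omega$ span a dense subspace, so $T_1$ and $T_2$ commute.

Finally, $\mathcal A_1$ preserves $\mathcal K_1$. Its restriction to $\mathcal K_1$ is faithful, because $L^\infty(\mathcal F_2)\subset\mathcal A_1'$ and $L^\infty(\mathcal F_2)\mathcal K_1$ is total. On $\mathcal K_1$ the abelian algebra $L^\infty(\mathcal F_1)$ has a cyclic vector, so it is maximal abelian. It therefore contains the commutant of the restriction of $\mathcal A_1$. An algebra with abelian commutant is of type I, and its centre is that commutant. ∎

## 6 The main theorems

We can now read off the properties of the local algebras.

**Theorem 2 (Finite speed of propagation and Haag duality).** *Let $\lambda>0$ and $\sigma,h\in\mathbb R$, and let $\mu$ be a phase in the sense of Definition 1.*

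(i) *For every open $O\subset\mathbb R^2$ and every open $\mathcal N\supset\{0\}\times O$,*
$$\mathcal M(D(O))\subset\mathcal M(\mathcal N).$$

(ii) *For every nonempty compact $B\subset\mathbb R^2$,*
$$\mathcal M\big(D(\mathbb R^2\setminus B)\big)'=\bigcap_{\delta>0}\mathcal M\big(D(B^\delta)\big).$$

**Proof.** (i) Let $f\in C_c^\infty(D(O))$, and let $B\subset O$ be the compact set $\{y:|y-x|\le|t|\text{ for some }(t,x)\in\operatorname{supp}f\}$. Choose an admissible pair and $\tau\le r_1$ so small that $(-\tau,\tau)\times K_1\subset\mathcal N$. The support of $f$ is spacelike to $(-\tau,\tau)\times K_2$. So $e^{i\Phi(f)}\in\mathcal M(\mathcal N)$ by (5.1).

(ii) For $\tau\le r_1$ we have $(-\tau,\tau)\times K_2\subset D(\mathbb R^2\setminus B)$ and $(-\tau,\tau)\times K_1\subset D(B^{2r_2})$. So (5.1) gives the inclusion from left to right. Conversely, each compact subset of $D(\mathbb R^2\setminus B)$ is spacelike to $D(B^\delta)$ for small $\delta$. ∎

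Let $\mathcal O_r=D(\{|x|<r\})$. A representation $\pi$ of the norm closure of $\bigcup_r\mathcal M(\mathcal O_r)$ satisfies the *DHR criterion* if, for every double cone $\mathcal O$, it is unitarily equivalent to the vacuum representation on the $C^*$-algebra generated by the double cones spacelike to $\mathcal O$.

**Theorem 3 (Absence of sectors).** *In the setting of Theorem 2 the following hold.*

(i) *For $r<R$ there is a type I factor $\mathcal I$ with $\mathcal M(\mathcal O_r)\subset\mathcal I\subset\mathcal M(\mathcal O_R)$.*

(ii) *Every representation satisfying the DHR criterion is a direct sum of copies of the vacuum representation.*

**Proof.** (i) Let $B=\{|x|\le r\}$. Choose admissible pairs $(r_1,r_2)$ and $(r_3,r_4)$ with $r_2<r_3$ and $r_4<(R-r)/2$, and let $\tau<r_1/2$. Let $\mathcal A$ be the algebra $\mathcal A_1$ for the first pair, and $\mathcal B$ the algebra $\mathcal A_2$ for the second. By Theorem 1 they commute and are of type I. They contain the time translates by $|t|<\tau$ of $\mathcal M(\mathcal O_r)$ and of $\mathcal M(\mathcal O_R)'$ respectively.

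By Lemma 6(i) with $K=\emptyset$ and lower semicontinuity of entropy, the joint law of the fields on $\{d_B<r_2\}$ and $\{d_B>r_3\}$ is absolutely continuous with respect to the product of its marginals. So multiplication extends normally to the tensor product of the centres of $\mathcal A$ and $\mathcal B$. Decompose both algebras into homogeneous parts, each of which is its centre tensored with a type I factor. Commuting type I factors split off as tensor factors of the Hilbert space. Hence multiplication extends to a normal representation of $\mathcal A\,\bar\otimes\,\mathcal B$. Its support is a nonzero central projection $E\in L^\infty(\nu\otimes\nu)$.

Let $E'\in\mathcal M(\mathcal O_r)\,\bar\otimes\,\mathcal M(\mathcal O_R)'$ be a projection with $EE'=0$, and put $U(t)=e^{itH}\otimes e^{itH}$. Then $E$ commutes with $U(t)E'U(-t)$ for small $t$, and $U$ has a positive generator. By Borchers' lemma [Bo], these conditions imply $EU(t)E'=0$ for all $t$. Averaging over $t$ in the state $\Omega\otimes\Omega$ gives $\langle E\rangle\langle E'\rangle=0$. Since $\langle E\rangle>0$, the Reeh–Schlieder theorem gives $E'=0$.

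Thus multiplication is an isomorphism of $\mathcal M(\mathcal O_r)\,\bar\otimes\,\mathcal M(\mathcal O_R)'$ onto $\mathcal M(\mathcal O_r)\vee\mathcal M(\mathcal O_R)'$. Both algebras have cyclic and separating vectors, so the isomorphism is implemented by a unitary. We take for $\mathcal I$ the image of the algebra of all bounded operators on the first tensor factor.

(ii) We adapt an argument used by Müger [Mü] in two dimensions. We may assume that $\pi$ acts on $L^2(\nu)$ and is the identity on double cones spacelike to $\mathcal O_1$. Fix a type I factor with $\mathcal M(\mathcal O_2)\subset\mathcal I\subset\mathcal M(\mathcal O_3)$.

Given $R>3$, let $y$ be a spatial vector with $|y|>R+2$. Choose a unitary $u$ such that $u\pi(\cdot)u^*$ is the identity on double cones spacelike to $\mathcal O_1+y$. Then $\pi(x)=u^*xu$ on $\mathcal M(\mathcal O_R)$. Also, $u$ commutes with the algebras spacelike to both $\mathcal O_1$ and $\mathcal O_1+y$. Theorem 2(ii), applied to the union of two discs, gives $u\in\mathcal I\vee\mathcal M(\mathcal O_2+y)$.

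Hence $\pi$ is normal on $\mathcal M(\mathcal O_R)$ and is the identity on $\mathcal I'\cap\mathcal M(\mathcal O_R)$. The vacuum representation is irreducible, so these relative commutants generate $\mathcal I'$ as $R\to\infty$. It follows that $\pi(\mathcal I)\subset\mathcal I$. A normal unital endomorphism of a type I factor has the form $x\mapsto\sum_iv_ixv_i^*$, with isometries $v_i\in\mathcal I$ satisfying $\sum_iv_iv_i^*=1$. This formula also holds on $\mathcal I'\cap\mathcal M(\mathcal O_R)$, hence on every $\mathcal M(\mathcal O_R)$. It is the required decomposition of $\pi$. ∎

## A Appendix: Some correlation inequalities

The following hold for lattice $\varphi^4$ measures with site-dependent mass and field, see [FFS, GJ2]. Conditioning on a set of sites produces a measure of the same kind, with infinite mass on that set and a modified field.

- **Griffiths.** In a nonnegative field, monomials have nonnegative expectations and covariances. So moments increase when the mass is lowered or the field is raised.
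- **FKG.** In any field, increasing functions are positively correlated. The measure increases stochastically with the field and with the conditioned values.
- **GHS.** In a nonnegative field, third cumulants are nonpositive.
- **Lebowitz.** In zero field, $\operatorname{Cov}(\varphi(z)^2,\varphi(w)^2)\le2G_V(z,w)^2$.
- **Ding–Song–Sun** ([DSS], and [BD, Section 2] for $\varphi^4$). In any field, $0\le\operatorname{Cov}(\varphi(z),\varphi(w))\le G_V(z,w)$.

For constant mass and field, the measure is reflection positive through sites and bonds. It also satisfies Gaussian domination [FSS]: if $\int f=0$, then $\mathbb Ee^{\varphi(f)}\le\exp\frac12\langle f,(-\Delta)^{-1}f\rangle$. The second order term of this inequality is the infrared bound.

Finally we recall the random walk representation [BFSp, BFS]. Let $\omega$ be the walk with generator $\Delta$, let $\ell_T(w)=\varepsilon^{-3}\int_0^T1_{\omega_r=w}\,dr$, and let $\langle\cdot\rangle_V$ be the zero-field expectation with mass $a+V$. Put
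$$Z_V(\ell)=\Big\langle\exp\Big(-\int(a+V+\lambda\varphi^2+\lambda\ell)\,\ell\Big)\Big\rangle_V.$$
Then, for polynomials $F$,
$$\langle\varphi(y)F\rangle_V=\int_0^\infty E_y\big[Z_V(\ell_T)\,\langle\partial F(\omega_T)\rangle_{V+2\lambda\ell_T}\big]\,dT.\tag{A.1}$$
Directly from the definition of $Z_V$,
$$Z_V(\ell+\ell')=Z_V(\ell)\,Z_{V+2\lambda\ell}(\ell').\tag{A.2}$$
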